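\documentclass[12pt]{article}
\usepackage{latexsym, amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \dist {{\rm dist}}
\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \ZZ {\mathbb Z}
\def \TT {\mathbb T}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \osc {\mathrm{Osc}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Lipschitz functions on the sphere of a finite-dimensional normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $1$-Lipschitz function on the unit sphere of any $n$-dimensional normed space is constant, up to an error $\eps$, on the sphere of a subspace of dimension $\exp(c_\eps (\log n)^{2/3})$. The exponent $2/3$ is optimal, even when the function is a norm. The classical bound, which follows from Dvoretzky's theorem, is $c_\eps \log n$. For the space $\ell_\infty^n$ we obtain dimension $n^{c\eps}$. The same argument shows that a $1$-Lipschitz function on the flat torus $\TT^n$ is constant up to $\eps$ on a parallel subtorus of dimension $c \eps \sqrt n$, which is sharp.
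\end{abstract}

\section{Background and Results}

A Lipschitz function on a high-dimensional Euclidean sphere is almost constant on a great subsphere of proportional dimension. This discovery of Milman \cite{M} underlies his proof of Dvoretzky's theorem, and it is the basic example of the {\it spectrum} phenomenon. Milman also observed that the phenomenon persists on the unit sphere of every finite-dimensional normed space: one passes to a roughly Euclidean subspace and applies the Euclidean result there. In \cite{ORS} this fact is called the first stabilization principle. Its infinite-dimensional version holds in $c_0$, by Gowers \cite{G}, and fails in Hilbert space, by the solution of the distortion problem due to Odell and Schlumprecht \cite{OS}.

\medskip How large is the subspace in the finite-dimensional principle? In an $n$-dimensional space the argument above yields dimension of order $\log n$. It cannot yield more, since $\ell_\infty^n$ has no larger Euclidean subspaces. We are not aware of a better general bound in the literature. When the function is itself an equivalent norm, dimension $\exp(c_\eps \sqrt{\log n})$ may be obtained from the Alon--Milman theorem \cite{AlM} and the blocking argument of James \cite{J}. Nor are we aware of an example ruling out a power of $n$. The dependence on $\eps$ in Dvoretzky's theorem, recently shown to be polynomial by Klartag and Moshe \cite{KM}, is a separate matter. Here $\eps$ is fixed and $n$ tends to infinity.

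\medskip We fix some notation. All normed spaces are real, $S(X)$ is the unit sphere of $X$, and $\osc(f;A) = \sup_A f - \inf_A f$. The letters $c, C, C_1$ stand for positive universal constants, whose values may change between occurrences. Let $k(n,\eps)$ be the largest integer $k$ with the following property: for any $n$-dimensional normed space $X$ and any $1$-Lipschitz function $f: S(X) \to \RR$, there is a $k$-dimensional subspace $E \subseteq X$ with $\osc(f;S(E)) \leq \eps$. Our main result identifies the exponent that governs its growth.

\begin{theorem} \label{thm_main}
For any $0 < \eps < 1$ and $n \geq n_0(\eps)$,
$$ \exp \left( c \eps^3 (\log n)^{2/3} \right) \leq k(n,\eps) \leq \exp \left( (\log n)^{2/3 + 6 \eps} \right). $$
\end{theorem}

Thus $2/3$ is the largest exponent $\beta$ for which a bound $k(n,\eps) \geq \exp(c_\eps (\log n)^\beta)$ holds for all $\eps$. In particular, the spectrum is attained on subspaces much larger than those provided by Dvoretzky's theorem, yet there is no polynomial bound. The upper estimate comes from a finite-dimensional distortion theorem.

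\begin{theorem} \label{thm_dist}
Let $r \geq 1$ be an integer and let $n \geq n_0(r)$. There exist two norms $\| \cdot \| \leq \| \cdot \|' \leq 2 \| \cdot \|$ on $\RR^n$, invariant under permutations and sign changes of the coordinates, with the following property. Any subspace $E \subseteq \RR^n$ with
$$ \log \dim E \geq C (\log n)^{\frac{2}{3} + \frac{1}{3r}} \log \log n $$
contains vectors $x,y$ with $\|x\| = \|y\| = 1$ and $\|x\|' - \|y\|' \geq 1/(2r)$.
\end{theorem}

The space $\ell_\infty^n$, which is the worst case for Dvoretzky's theorem, is far from being the worst case here.

\begin{theorem} \label{thm_cube}
Let $0 < \eps < 1$, $k \geq 2$ and $n \geq k^{C/\eps}$. For any $1$-Lipschitz function $f: S(\ell_\infty^n) \to \RR$ there exist $k$ disjointly supported unit vectors whose span $E$ satisfies $\osc(f; S(E)) \leq \eps$.
\end{theorem}

This is a finite version of Gowers' theorem with a polynomial bound. The finite versions in \cite{ORS, O, Ty} produce vectors with successive supports, which is a stronger requirement, but they rest on Ramsey theory and their bounds are enormous. Our supports are interlaced. Theorem \ref{thm_cube} is sharp up to the value of $C$. Indeed, for $n \geq 3$ and $p = \log n$, the function $f(x) = \|x\|_p / e$ is $1$-Lipschitz. On the sphere spanned by $k$ disjointly supported vectors its oscillation is at least $(k^{1/p}-1)/e \geq \log k / (e \log n)$.

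\medskip The proof of Theorem \ref{thm_cube} uses only the product structure of the cube, and it applies equally well to the torus $\TT^n = (\RR / \ZZ)^n$. A {\it parallel subtorus} is obtained by fixing some of the coordinates. Faifman and Klartag \cite{FK} established the existence of a spectrum for measurable Lipschitz functions on $\TT^\infty$. In finite dimensions, Faifman, Klartag and Milman \cite{FKM} found a parallel subtorus of dimension $c \log n / (\log \log n + \log (1/\eps))$ on which a given $1$-Lipschitz function oscillates by at most $\eps$, and they left open whether this is optimal. The correct order is $\eps \sqrt{n}$. Write $\dist_p$ for the $\ell_p$-sum of the distances on the $n$ circles.

\begin{theorem} \label{thm_torus}
Let $1 \leq p \leq \infty$, $1 \leq k \leq n$ and let $f: \TT^n \to \RR$ be $1$-Lipschitz with respect to $\dist_p$. Then a uniformly chosen $k$-dimensional parallel subtorus $M$ satisfies
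$$ \EE \, \osc(f;M) \leq \frac{2k}{n^{1-1/p}}. $$
\end{theorem}

Only the factor $2$ can be improved: the $1$-Lipschitz function $(2\pi)^{-1} n^{1/p-1} \sum_i \cos (2 \pi x_i)$ has oscillation $k / (\pi n^{1-1/p})$ on every $k$-dimensional parallel subtorus.

\medskip Let us indicate where the exponent $2/3$ comes from. If Gaussian subspaces of dimension $k$ do not suffice, then $X$ contains a power of $n$ unit vectors whose signed sums have norm at most $k^3$. View the logarithm of the norm of a random partial sum as a function of the logarithm of its density. This function increases by $O(\log k)$ along an interval of length $c \log n$. Hence a parabola of curvature about $\log k / (\log n)^2$ touches it from above. If $(\log k)^3 \ll (\log n)^2$, the parabola is nearly linear on intervals of length $\log k$. This lets us construct a random vector whose distribution is nearly reproduced by linear combinations of $k$ disjoint copies. In the example of Theorem \ref{thm_dist} the parabola is built into the norm.

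\medskip Several ideas are borrowed. The random vector just mentioned is an approximate eigenvector of dilations, as in Krivine's theorem \cite{Kr, Lem} and its quantitative form by Amir and Milman \cite{AmM}. The first reduction follows Talagrand's proof \cite{Ta} of the Alon--Milman theorem. Lemma \ref{lem_replace} is a Lindeberg-type replacement argument, close to McDiarmid's comparison theorem for percolation \cite{McD}. Lemma \ref{lem_entropy} is a variant of Marton's coupling \cite{Ma}. Lemma \ref{lem_profile} is in the spirit of the work of Figiel and Johnson \cite{FJ} and of Bourgain \cite{B} on large subspaces of $\ell_\infty^n$.

\medskip We do not know whether $k(n,\eps) = \exp((\log n)^{2/3 + o(1)})$ for a fixed small $\eps$, or whether the term proportional to $\eps$ in the exponent is needed.

\section{Proofs}

\subsection{Products of random intervals}

Let $\Omega$ be $\RR$ or $\TT$. By an interval in $\Omega$ we mean a non-empty compact connected subset. For $U \subseteq \Omega$ we write $U_h = \{ x \, ; \, \dist(x,U) \leq h \}$.

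\begin{lemma} \label{lem_replace}
Let $A, B$ be random intervals in $\Omega$ such that for any closed set $U \subseteq \Omega$,
\begin{equation} \PP(A \cap U \neq \emptyset) \leq \PP(B \cap U \neq \emptyset). \label{eq_hit} \end{equation}
Let $A_1,\ldots,A_n$ and $B_1,\ldots,B_n$ be independent copies of $A$ and of $B$. Then for any continuous $F: \Omega^n \to \RR$ and $a \in \RR$,
$$ \PP \Big( \max_{A_1 \times \ldots \times A_n} F \geq a \Big) \leq \PP \Big( \max_{B_1 \times \ldots \times B_n} F \geq a \Big). $$
\end{lemma}

\begin{proof}
We replace $A_i$ by $B_i$, one index at a time. Condition on all factors except for the $i$-th. Let $g(y)$ be the maximum of $F$ when the $i$-th coordinate equals $y$ and the other coordinates range over their factors. The set $U = \{ g \geq a \}$ is closed, and the maximum over the whole product is at least $a$ exactly when the $i$-th factor meets $U$. By (\ref{eq_hit}), the replacement does not decrease the probability of this event.
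\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_torus}]
Put $\delta = k/n$ and let $\xi$ be uniform in $\TT$. Let $A = \TT$ with probability $\delta$ and $A = \{ \xi \}$ otherwise, the choice being independent of $\xi$. Let $B$ be the arc of length $\delta$ centered at $\xi$. If $U$ is a non-empty closed set of measure $|U|$, then
$$ \PP(A \cap U \neq \emptyset) = \delta + (1-\delta) |U| \leq \min \{ 1, |U| + \delta \} \leq |U_{\delta/2}| = \PP(B \cap U \neq \emptyset). $$
All points of $\prod_i B_i$ lie within $\dist_p$-distance $\delta n^{1/p}/2$ of its center. Lemma \ref{lem_replace}, applied to $f$ and to $-f$, therefore gives $\EE \, \osc(f; \prod_i A_i) \leq \delta n^{1/p}$.

Given its dimension, $\prod_i A_i$ is a uniformly chosen parallel subtorus. The dimension is a binomial variable whose mean is the integer $k$, so it is at least $k$ with probability at least $1/2$ (see \cite{KB}). Since the expected oscillation is non-decreasing in the dimension, the theorem follows.
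\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cube}]
Let $h > 0$ be a small multiple of $\eps$, to be chosen below, and define $\beta$ by $e^{\beta h} = 2k+1$. Let $\mu$ be the measure on $\RR$ with density $\beta e^{-\beta |s|}/2$. If $V \subseteq \RR$ is non-empty and $v = \dist(0,V) \geq h$, then $V_h$ contains $[v-h,v]$ or its reflection. Hence
\begin{equation} \mu(V_h) \geq k e^{-\beta v} = k \cdot \mu \{ s \, ; \, |s| \geq v \} \geq k \mu(V). \label{eq_expand} \end{equation}
Let $\xi$ have law $\mu$. Independently of $\xi$, set $A = \{ \xi \}$ with probability $1/k$ and $A = [-|\xi|, |\xi|]$ otherwise. Set $B = [\xi - 2h, \xi + 2h]$, so that $\PP(B \cap U \neq \emptyset) = \mu(U_{2h})$.

We verify (\ref{eq_hit}) for a non-empty closed set $U$. If $\dist(0,U) \geq h$, then by (\ref{eq_expand}),
$$ \PP(A \cap U \neq \emptyset) \leq \PP(|\xi| \geq \dist(0,U)) \leq \mu(U_h) \leq \mu(U_{2h}). $$
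Otherwise consider $V = \RR \setminus U_{2h}$, which we may assume to be non-empty. Then $\dist(0,V) \geq h$ and $V_h \cap U = \emptyset$, so
$$ \PP(A \cap U = \emptyset) \geq \mu(V_h)/k \geq \mu(V) = 1 - \mu(U_{2h}). $$
This proves (\ref{eq_hit}).

\medskip Extend $f$ to a $1$-Lipschitz function on the cube $[-1,1]^n$. Let $\pi: \RR^n \to [-1,1]^n$ be the coordinatewise truncation and put $F = f \circ \pi$. This function is $1$-Lipschitz for the $\ell_\infty$-norm, hence also for the Euclidean norm. Let $\Xi = (\xi_1,\ldots,\xi_n)$ have law $\mu^n$ and set $m = \EE F(\Xi)$. The concentration inequality for the product exponential measure (see \cite{Le}) states that
$$ \PP(|F(\Xi) - m| \geq s) \leq C e^{-c \beta s} \qquad \qquad (s > 0). $$
For $s = C_1 h$ with a suitable $C_1$, the right-hand side is at most $1/(16k)$. We apply Lemma \ref{lem_replace} to $F$ and to $-F$, and obtain
\begin{equation} \PP \Big( \max_{A_1 \times \ldots \times A_n} |F - m| \geq (C_1+2) h \Big) \leq \frac{1}{8k}. \label{eq_box} \end{equation}
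We now fix $h = \eps / (2C_1+4)$.

\medskip Let $J_1,\ldots,J_n$ be uniform in $\{1,\ldots,k\}$, independent of each other and of $\Xi$. Let $u_j$ be the restriction of $\pi(\Xi)$ to the set $\{ i \, ; \, J_i = j \}$. For an index $j$ and a sign $\sigma$, consider the box whose $i$-th factor is $\{ \sigma \xi_i \}$ if $J_i = j$ and $[-|\xi_i|, |\xi_i|]$ otherwise. Each of these $2k$ boxes is distributed as $\prod_i A_i$. If $\| t \|_\infty = 1$ and $t_j = \sigma$, then $\sum_l t_l u_l$ belongs to the image under $\pi$ of the corresponding box. By (\ref{eq_box}), with probability at least $3/4$,
$$ \Big| f \Big( \sum_l t_l u_l \Big) - m \Big| \leq \eps/2 \qquad \qquad \text{whenever } \|t\|_\infty = 1. $$
Finally, $\PP(\|u_j\|_\infty < 1) = (1 - e^{-\beta}/k)^n \leq 1/(4k)$ as soon as $n \geq k e^{\beta} \log (4k)$. This holds when $n \geq k^{C/\eps}$. Hence with probability at least $1/2$ the vectors $u_1,\ldots,u_k$ are as required.
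\end{proof}

\subsection{The lower bound}

Throughout this subsection, $X$ is an $n$-dimensional normed space, $f: S(X) \to \RR$ is $1$-Lipschitz and $0 < \eps < 1$. Subtracting a constant, we may assume that $|f| \leq 2$. We say that $f$ {\it stabilizes in dimension $m$} if $\osc(f;S(E)) \leq \eps$ for some subspace $E$ with $\dim E \geq m$.

Let $\delta = c_0 \eps$, where $c_0 > 0$ is a sufficiently small universal constant. Let $k$ be an integer that is sufficiently large in terms of $\eps$, and denote
$$ \kappa = \log k, \qquad \qquad W = \lceil \delta^{-2} \rceil \kappa. $$

\begin{lemma} \label{lem_crit}
Let $U: \RR^k \to X$ be a random linear map, let $\Sigma$ be the unit sphere of a norm on $\RR^k$, and let $Y$ be a random vector in $X$ with $0 < \EE \|Y\| < \infty$. Assume that for any $1$-Lipschitz function $h: X \to \RR$,
$$ \EE \sup_{t \in \Sigma} |h(Ut) - \EE h(Y)| \leq 400 \delta \cdot \EE \|Y\|. $$
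Then $f$ stabilizes in dimension $k$.
\end{lemma}

\begin{proof}
The function $F(x) = \|x\| f(x / \|x\|)$, with $F(0) = 0$, is $4$-Lipschitz. Put $a = \EE \|Y\|$ and $\delta' = 2000 \delta \leq \eps/12$. We apply the assumption to the norm and to $F/4$. This gives an outcome in which $|\|x\| - a| \leq \delta' a$ and $|F(x) - \EE F(Y)| \leq \delta' a$ for all $x \in U(\Sigma)$. In particular $U$ is injective. For $x,y \in U(\Sigma)$,
$$ \|x\| \cdot \left| f \Big( \frac{x}{\|x\|} \Big) - f \Big( \frac{y}{\|y\|} \Big) \right| \leq |F(x) - F(y)| + 2 \big| \|x\| - \|y\| \big| \leq 6 \delta' a. $$
Since $\|x\| \geq a/2$, the image of $U$ is the desired subspace.
\end{proof}

A {\it system} is a finite family $(v_i)_{i \in V}$ of unit vectors in $X$. Its {\it size} is $\# V$. For $x \in \RR^V$ and $A \subseteq V$ we set
$$ Tx = \sum_{i \in V} x_i v_i, \qquad \|x\|_V = \max_{\pm} \Big\| \sum_{i \in V} \pm x_i v_i \Big\| = \sup_{\psi \in S(X^*)} \sum_{i \in V} |x_i \psi(v_i)|, \qquad w(A) = \| 1_A \|_V. $$
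The norm $\|x\|_V$ is non-decreasing in each $|x_i|$ and dominates $\|Tx\|$. We call $w(V)$ the {\it width} of the system.

Suppose that $A_1,\ldots,A_m \subseteq V$ are disjoint and $w(A_j) \geq b > 0$ for all $j$. Choose signs that attain $w(A_j)$ and normalize the resulting $m$ sums. This produces a system of size $m$ and width at most $w(\bigcup_j A_j)/b$. We refer to this operation as {\it blocking}.

Write $V_\rho$ for the random subset of $V$ that contains each element independently with probability $\rho$. By the inequalities of Chebyshev and Markov,
\begin{equation} \text{if } \rho \# V \geq 8, \text{ then some } A \subseteq V \text{ has } \# A \geq \rho \# V / 2 \text{ and } w(A) \leq 4 \, \EE w(V_\rho). \label{eq_select} \end{equation}
From now on $\gamma = c \eps / \log(1/\delta) \leq 1$, where $c$ is small enough for the next lemma to hold.

\begin{lemma} \label{lem_james}
If $X$ contains a system of size at least $\sqrt{k}$ and width at most $\delta^{-5}$, then $f$ stabilizes in dimension $k^\gamma$.
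\end{lemma}

\begin{proof}
We first recall the argument of James: a system of size $m^r$ and width at most $(3/2)^r$ yields a system of size $m$ and width at most $3/2$. For $r > 1$, split the system into $m$ equal parts. If some part has width at most $(3/2)^{r-1}$, use induction. Otherwise use blocking.

We apply this with $r = \lceil 5 \log(1/\delta) / \log (3/2) \rceil$ and $m = \lfloor k^{1/(2r)} \rfloor$. For the new system, $\|Tx\| \leq \frac{3}{2} \|x\|_\infty$. Changing the sign of the largest coordinate of $x$, we also see that $\|Tx\| \geq (2 - \frac{3}{2}) \|x\|_\infty$. Hence $x \mapsto f(Tx / \|Tx\|)$ is $6$-Lipschitz on $S(\ell_\infty^m)$. Theorem \ref{thm_cube} shows that $f$ stabilizes in dimension $\lfloor m^{\eps/(6C)} \rfloor \geq k^\gamma$.
\end{proof}

The following estimate goes back to Gin\'e and Zinn \cite{GZ}.

\begin{lemma} \label{lem_sym}
Let $Z = (Z_i)_{i \in V}$ have independent, identically distributed, bounded, symmetric coordinates. Then $\EE \|Z\|_V \leq w(V) \cdot \EE |Z_i| + 4 \, \EE \|TZ\|$.
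\end{lemma}

\begin{proof}
Let $(\sigma_i)$ be independent random signs. By symmetrization and by the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT}, with suprema over $\psi \in S(X^*)$,
$$ \EE \sup_\psi \sum_i (|Z_i| - \EE |Z_i|) |\psi(v_i)| \leq 2 \, \EE \sup_\psi \Big| \sum_i \sigma_i |Z_i \psi(v_i)| \Big| \leq 4 \, \EE \sup_\psi \Big| \sum_i \sigma_i Z_i \psi(v_i) \Big|. $$
The right-hand side equals $4 \, \EE \|TZ\|$.
\end{proof}

The next lemma plays the role of a concentration inequality. It says that a change of measure with small entropy costs a sparse random set of coordinates, together with a few arbitrary ones.

\begin{lemma} \label{lem_entropy}
Let $r \geq 1$ be an integer and assume that $w(A) \leq b$ whenever $\# A \leq r$. Let $Z = (Z_i)_{i \in V}$ have independent, identically distributed coordinates with $|Z_i| \leq 3$. Let $Y$ be a random vector whose law has relative entropy $\mathcal H < \infty$ with respect to the law of $Z$. Then for $0 < \eta < 1$ and any function $h$ that is $1$-Lipschitz with respect to $\| \cdot \|_V$,
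$$ |\EE h(Y) - \EE h(Z)| \leq 2 \, \EE \| 1_{V_\eta} Z \|_V + 3b \left( 2 + \frac{4 \mathcal H}{\eta r} \right), $$
where $V_\eta$ is independent of $Z$.
\end{lemma}

\begin{proof}
Order $V$, and let $\nu$ be the law of $Z_i$. Let $g_i$ be the conditional density of $Y_i$ with respect to $\nu$, given the preceding coordinates of $Y$. By the chain rule,
$$ \mathcal H = \sum_i \EE \int (g_i \log g_i - g_i + 1) \, d\nu. $$
For $g \geq 0$ and $u = |g-1|$, Taylor's formula gives $g \log g - g + 1 \geq u^2/(2+2u)$. This is at least $\eta u / 4$ when $u \geq \eta$. Consequently,
\begin{equation} \sum_i \EE \int (|g_i - 1| - \eta)_+ \, d \nu \leq 4 \mathcal H / \eta. \label{eq_chain} \end{equation}
We couple $Y$ and $Z$ one coordinate after the other, using the decompositions
\begin{align*}
g_i & = \min \{ g_i, 1 \} + \min \{ (g_i - 1)_+, \eta \} + (g_i - 1 - \eta)_+, \\
1 & = \min \{ g_i, 1 \} + \min \{ (1 - g_i)_+, \eta \} + (1 - g_i - \eta)_+.
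\end{align*}
Given the past, with probability $\int \min \{ g_i, 1 \} d\nu$ we draw $Y_i = Z_i$ from the common first summand. Otherwise we draw $Y_i$ from the remaining summands of the first line, and $Z_i$ from those of the second line. Let $O$ and $D$ be the sets of indices for which $Y_i$ came from the second and from the third summand, respectively. Define $O'$ and $D'$ in the same way for $Z$. Then
$$ \| Y - Z \|_V \leq \| 1_O Y \|_V + \| 1_{O'} Z \|_V + 3 w(D) + 3 w(D'). $$
Given the past, the probability that $i \in O$ and $|Y_i| > s$ is at most $\eta \, \PP(|Z_i| > s)$, for any $s \geq 0$. We may thus replace the coordinates of $1_O Y$, from the last to the first, by those of an independent copy of $1_{V_\eta} Z$, without decreasing the expected norm. Hence $\EE \| 1_O Y \|_V \leq \EE \| 1_{V_\eta} Z \|_V$. The same bound holds for $1_{O'} Z$. Finally, $w(A) \leq b(1 + \# A / r)$ for every $A$, while $\EE(\# D + \# D')$ is the left-hand side of (\ref{eq_chain}).
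\end{proof}

For $G \geq 1$ denote $H(G) = W (3 + \sqrt{\log G})$. The main step is the following.

\begin{proposition} \label{prop_main}
Let $V$ be a system of width at most $G$, where $1 \leq G \leq k^3$, and let $\rho = e^{-H(G)}$. Assume that for some $b \geq 1$,
\begin{enumerate}
\item[(i)] $w(A) \leq b$ for all $A \subseteq V$ with $\# A \leq k^4$;
\item[(ii)] $\EE w(V_\rho) \geq b / \delta$.
\end{enumerate}
Then $f$ stabilizes in dimension $k^\gamma$.
\end{proposition}

\begin{proof}
Abbreviate $H = H(G)$. Let $S$ and $(S_i)_{i \in V}$ be independent random variables with density $\rho e^s$ on $(-\infty, H]$. For a bounded Borel function $\vphi$ on $\RR$ set
$$ N(\vphi) = \EE \big\| (\vphi(S_i))_{i \in V} \big\|_V. $$
This is a seminorm, monotone in $|\vphi|$. Note that $N(1_I) = \EE w(V_\pi)$ for $\pi = \PP(S \in I)$.

\medskip {\it Step 1: Choosing a scale.} Let $\psi(s) = \exp(-s_+^2 / W^2)$. Consider the intervals $I_j = ((j-1)\kappa, j \kappa]$, for integers $j \leq H / \kappa$. Let $a$ be the maximum of $N(\psi 1_{I_j})$ over $j$. Since $N(1_{I_j}) \leq N(1_{I_0})$ for $j \leq 0$, the maximum is attained at some $j_0 \geq 0$. As $\PP(S \in I_0) \geq \rho/2$, subadditivity and (ii) give
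$$ a \geq N(1_{I_0}) \geq b/(2\delta) \geq 1. $$
On the other hand $a \leq G \psi((j_0-1)\kappa)$. Therefore $s_0 = j_0 \kappa$ satisfies
\begin{equation} 0 \leq s_0 \leq \kappa + W \sqrt{\log G} = H - 3W + \kappa. \label{eq_s0} \end{equation}
Put $\lambda = 2 s_0 / W^2$ and $\tau(s) = \psi(s_0) e^{-\lambda(s - s_0)}$. From (\ref{eq_s0}) and $\log G \leq 3 \kappa$ we see that $0 \leq \lambda \leq 1$. The function $-\log \psi$ is convex, its second derivative is at most $2/W^2$, and $-\log \tau$ is its tangent at $s_0$. Hence
$$ \psi(s) \leq \tau(s) \leq \psi(s) \exp \left( (s-s_0)^2/W^2 \right). $$
Since $e^4 < 55$, it follows that
\begin{equation} N(\tau 1_{I_{j_0}}) \geq a, \qquad \qquad N(\tau 1_{I_j}) \leq 55 a \quad \text{whenever } I_j \subseteq [s_0 - 2W, s_0 + 2W]. \label{eq_windows} \end{equation}

\medskip {\it Step 2: The case of a small slope.} Suppose that $e^{\lambda \kappa} \leq 1/\delta$. Then $\tau \leq \psi(s_0)/\delta$ on $I_{j_0}$ and $\tau \geq \delta \psi(s_0)$ on $I_{j_0+1}$. By (\ref{eq_windows}),
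$$ N(1_{I_{j_0+1}}) \leq K \cdot N(1_{I_{j_0}}), \qquad \qquad \text{where } K = 55 \delta^{-2}. $$
Divide $I_{j_0+1}$ into $k$ intervals of equal probability. Each of them has the same probability as $I_{j_0}$. Let $A_l$ be the set of indices $i$ for which $S_i$ falls in the $l$-th interval, and let $A = \bigcup_l A_l$. Then $\EE \sum_l w(A_l) \geq (k/K) \EE w(A)$. So there is an outcome with $A \neq \emptyset$ and $\sum_l w(A_l) \geq (k/K) w(A)$.

Since $w(A_l) \leq w(A)$, at least $k/(2K)$ of the sets $A_l$ satisfy $w(A_l) \geq w(A)/(2K)$. Blocking yields a system of size at least $k/(2K) \geq \sqrt{k}$ and width at most $2K \leq \delta^{-5}$, and Lemma \ref{lem_james} completes the proof in this case. We assume from now on that
\begin{equation} e^{-\lambda \kappa} < \delta. \label{eq_slope} \end{equation}

\medskip {\it Step 3: An approximate eigenvector.} Define
$$ \vphi(s) = \tau(s) \, e^{-\delta |s - s_0| / \kappa} \, 1_{\{ |s - s_0| \leq W \}}, \qquad \qquad \vphi_u(s) = e^{-\lambda u} \vphi(s-u), \qquad \qquad \alpha = N(\vphi). $$
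Then $0 \leq \vphi \leq 3$, and $\alpha \geq a/2 \geq b/(4 \delta)$ by (\ref{eq_windows}). For $|u| \leq 2 \kappa$ the function $\vphi_u$ is supported in $(-\infty,H]$, by (\ref{eq_s0}). Since $e^{-\lambda u} \tau(s-u) = \tau(s)$ and $\delta W / \kappa \geq 1/\delta$, for such $u$ we have $|\vphi_u - \vphi| \leq \chi$, where
$$ \chi(s) = (e^{2 \delta} - 1) \vphi(s) + e^{2 \delta - 1/\delta} \, \tau(s) \, 1_{\{ W - 2\kappa \leq |s - s_0| \leq W + 2 \kappa \}}. $$
Up to finitely many points, the last set is a union of eight of the intervals in (\ref{eq_windows}). Thus
\begin{equation} N(\chi) \leq 3 \delta \alpha + 440 e^{2 \delta - 1/\delta} a \leq 4 \delta \alpha. \label{eq_chi} \end{equation}
In particular $N(\vphi_{\pm \kappa}) \leq 2 \alpha$. Together with (\ref{eq_slope}), this shows that
\begin{equation} N(\vphi(\cdot - \kappa)) \leq 2 e^{\lambda \kappa} \alpha, \qquad \qquad N(\vphi(\cdot + \kappa)) \leq 2 \delta \alpha. \label{eq_shift} \end{equation}
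We will also use the following property of the density $\rho e^s$. Let $g$ be supported in $(-\infty,H]$ and let $u \geq 0$. If we keep the value $g(S)$ with probability $e^{-u}$, and replace it by zero otherwise, then the result is distributed as $g(S+u)$. We call this operation {\it thinning}.

\medskip Let $\sigma_i$ be random signs and let $J_i$ be uniform in $\{1,\ldots,k\}$, all independent of each other and of the variables $S_i$. For $t \in \RR^k$ define random vectors in $\RR^V$ by
$$ Z_i = \sigma_i \vphi(S_i), \qquad \qquad Z^t_i = \sigma_i t_{J_i} \vphi(S_i - \kappa), \qquad \qquad Z^*_i = \vphi(S_i - \kappa). $$
The vector $Z^t$ is linear in $t$, and $|Z^t_i| \leq \|t\|_\infty Z^*_i$. By (\ref{eq_s0}),
$$ G \cdot \EE \vphi(S) \leq 3 k^3 e^{s_0 + W - H} \leq 3 k^4 e^{-2W} \leq 1. $$
As $\alpha \geq 2$, Lemma \ref{lem_sym} implies that
\begin{equation} \EE \|TZ\| \geq (\alpha - 1)/4 \geq \alpha / 8. \label{eq_lower} \end{equation}
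Let $q = 1/\lambda \in [1,\infty)$ and let $\Sigma$ be the unit sphere of $\ell_q^k$. Fix a function $h: \RR^V \to \RR$ that is $1$-Lipschitz with respect to $\| \cdot \|_V$.

\medskip {\it Step 4: The expectation is almost independent of $t$.} We claim that
\begin{equation} |\EE h(Z^t) - \EE h(Z)| \leq 8 \delta \alpha \qquad \qquad \text{for all } t \in \Sigma. \label{eq_mean} \end{equation}
The numbers $p_j = |t_j|^q$ add up to one. Let $B = \{ j \, ; \, p_j \geq k^{-2} \}$ and $t' = 1_B t$. Then $\|t - t'\|_\infty \leq e^{-2 \lambda \kappa}$, and by (\ref{eq_slope}) and (\ref{eq_shift}),
$$ \EE \| Z^t - Z^{t'} \|_V \leq 2 e^{-\lambda \kappa} \alpha \leq 2 \delta \alpha. $$
For $j \in B$ write $p_j = e^{-u_j}$, so that $0 \leq u_j \leq 2 \kappa$ and $|t_j| = e^{-\lambda u_j}$. Let $\Phi$ be a bounded Borel function with $\Phi(0) = 0$. Substituting $s + \kappa - u_j$ for $s$ in the $j$-th integral below,
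$$ \EE \Phi(|Z_i^{t'}|) = \frac{1}{k} \sum_{j \in B} \int_{\RR} \Phi \big( |t_j| \vphi(s - \kappa) \big) \rho e^s ds = \sum_{j \in B} p_j \int_{\RR} \Phi \big( \vphi_{u_j}(s) \big) \rho e^s ds. $$
Let $J_i'$ be new independent indices with $\PP(J_i' = j) = p_j$. Define $\tilde Z_i = \sigma_i \vphi_{u_j}(S_i)$ if $J_i' = j \in B$, and $\tilde Z_i = 0$ if $J_i' \notin B$. The last identity shows that $\tilde Z$ has the same law as $Z^{t'}$. Moreover,
$$ |\tilde Z_i - Z_i| \leq \chi(S_i) + 1_{\{ J_i' \notin B \}} \vphi(S_i). $$
Since $\PP(J_i' \notin B) \leq 1/k$, the last term is stochastically dominated by $\vphi(S_i + \kappa)$, by thinning. From (\ref{eq_chi}) and (\ref{eq_shift}) we get $\EE \| \tilde Z - Z \|_V \leq 6 \delta \alpha$, and (\ref{eq_mean}) follows.

\medskip {\it Step 5: Uniformity in $t$.} Choose a set $\mathcal N \subseteq \Sigma$ with at most $(2k^2)^k$ points that is $k^{-2}$-dense in $\Sigma$ in the $\ell_\infty$-norm. Partition the probability space into at most $2 \# \mathcal N$ events, according to the point $t \in \mathcal N$ that maximizes $|h(Z^t) - \EE h(Z^t)|$ and to the sign of this difference. Ties are broken in a fixed order.

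After conditioning on such an event, of probability $\pi$, the law of the corresponding $Z^t$ has relative entropy at most $\log(1/\pi)$ with respect to its original law. The average of $\log(1/\pi)$ over the partition is at most $\log (2 \# \mathcal N) \leq 3 k \kappa$. We apply Lemma \ref{lem_entropy} to each event, with $r = k^4$ and $\eta = k^{-2}$. By thinning and (\ref{eq_shift}),
$$ \EE \| 1_{V_\eta} Z^t \|_V \leq \EE \| 1_{V_\eta} Z^* \|_V = N(\vphi(\cdot + \kappa)) \leq 2 \delta \alpha. $$
Averaging over the partition and recalling that $b \leq 4 \delta \alpha$, we obtain
$$ \EE \max_{t \in \mathcal N} |h(Z^t) - \EE h(Z^t)| \leq 4 \delta \alpha + 3b (2 + 12 \kappa / k) \leq 40 \delta \alpha. $$
Replacing a point of $\Sigma$ by a nearest point of $\mathcal N$ changes $h(Z^t)$ by at most $k^{-2} \|Z^*\|_V$. By (\ref{eq_shift}) and $\lambda \leq 1$, the expectation of this quantity is at most $2 \alpha / k \leq \delta \alpha$. In view of (\ref{eq_mean}) and (\ref{eq_lower}),
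$$ \EE \sup_{t \in \Sigma} |h(Z^t) - \EE h(Z)| \leq 50 \delta \alpha \leq 400 \delta \cdot \EE \|TZ\|. $$
This applies to the composition of $T$ with any $1$-Lipschitz function on $X$. Lemma \ref{lem_crit}, with $Ut = TZ^t$ and $Y = TZ$, shows that $f$ stabilizes in dimension $k$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_main}]
Let $n$ be large in terms of $\eps$, and set
$$ k = \left \lfloor \exp \left( \Big( \frac{\delta^2 \log n}{6 C_1} \Big)^{2/3} \right) \right \rfloor, $$
where $C_1$ is the universal constant in (\ref{eq_loss}) below. Then $\log n \leq k \leq n^{1/6}$ and $\gamma \kappa \geq c \eps^3 (\log n)^{2/3}$. Assume, for a contradiction, that $f$ does not stabilize in dimension $k^\gamma$.

\medskip Identify $X$ with $\RR^n$ so that the Euclidean unit ball is the ellipsoid of maximal volume in the unit ball of $X$. In particular the Euclidean norm dominates $\| \cdot \|$. Let $Y$ be a standard Gaussian vector and let $U$ be a standard Gaussian $n \times k$ matrix. We use Gaussian concentration on an $n^{-1/2}$-net of $S^{k-1}$, and the bound $2 \sqrt n$ for the expected Euclidean operator norm of $U$. For any $1$-Lipschitz $h: X \to \RR$ this gives
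$$ \EE \sup_{t \in S^{k-1}} |h(Ut) - \EE h(Y)| \leq C \sqrt{k \log n} \leq Ck. $$
By Lemma \ref{lem_crit}, we must have $\EE \|Y\| \leq k^2$.

The Dvoretzky--Rogers lemma (see \cite{MS}) provides $\lfloor n/2 \rfloor$ orthonormal vectors whose norms in $X$ are at least $1/4$. After normalization they form a system $V$ of width at most $4 \sqrt n$. Take $\rho = n^{-1/2}$ and apply Lemma \ref{lem_sym} to the indicator of $V_\rho$ multiplied by random signs. Comparing random signs with Gaussians, we find that
$$ \EE w(V_\rho) \leq 4 + C \, \EE \|Y\| \leq C k^2. $$
By (\ref{eq_select}), $X$ contains a system of size at least $n^{1/3}$ and width at most $k^3$.

\medskip We now reduce the width. Suppose that $V$ is a system of size $m \geq 16 e^{H(G)}$ and width at most $G$, where $(4/\delta)^4 \leq G \leq k^3$. We claim that $X$ contains a system of size at least $m e^{-H(G)}/4$ and width at most $G^{3/4}$.

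Take a maximal family of disjoint sets $A \subseteq V$ with $\# A \leq k^4$ and $w(A) > \sqrt{G}$. If these sets cover half of $V$, then there are at least $m/(2k^4)$ of them. Since $e^{H(G)} \geq k^4$, blocking proves the claim. Otherwise the uncovered part $V'$ has size at least $m/2$, and it satisfies condition (i) of Proposition \ref{prop_main} with $b = \sqrt G$. Condition (ii) must then fail, so $\EE w(V'_\rho) < \sqrt{G}/\delta$ for $\rho = e^{-H(G)}$. By (\ref{eq_select}), $V'$ has a subset of size at least $\rho m / 4$ and width at most $4 \sqrt{G}/\delta \leq G^{3/4}$. The claim is proven.

\medskip Apply the claim successively with $G_0 = k^3$ and $G_{i+1} = G_i^{3/4}$, for as long as $G_i \geq (4/\delta)^4$. The total decrease in the logarithm of the size is at most
\begin{equation} \sum_i (H(G_i) + \log 4) \leq 5W \sum_{i \geq 0} \sqrt{3 \kappa \cdot (3/4)^i} \leq C_1 \delta^{-2} \kappa^{3/2} \leq \frac{\log n}{6}. \label{eq_loss} \end{equation}
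Hence the size requirement of the claim is met at each step. We end with a system of size at least $n^{1/6}$ and width at most $(4/\delta)^4 \leq \delta^{-5}$. This contradicts Lemma \ref{lem_james}.
\end{proof}

\subsection{The upper bound}

Fix $r \geq 1$, let $n$ be large in terms of $r$, and denote
$$ L = \log n, \qquad \Lambda = \lceil L^{1/(3r)} \rceil, \qquad J = \Lambda^r, \qquad \Delta = J/L. $$
Then $L^{1/3} \leq J \leq 2 L^{1/3}$. For $j = 0,\ldots,J$ define $p_j \in [1,\infty]$ by $1/p_j = j \Delta$. Note that $n^{1/p_j} \leq e^{J^2}$. Our first goal is to find, in any large subspace, vectors that behave like sums of $m$ disjoint copies of a single vector. The $l$-th coordinate of $z \in \RR^n$ is denoted by $z(l)$.

\begin{lemma} \label{lem_profile}
Let $m_0 \geq 1$ be an integer and let $E \subseteq \RR^n$ be a subspace of dimension $d \geq (m_0 e^{J^2})^3$. Then there exist numbers $b_0,\ldots,b_J > 0$ and vectors $x_1,\ldots,x_{m_0} \in E$ such that
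$$ L^{-2} \leq \frac{\|x_m\|_{p_j}}{b_j m^{1/p_j}} \leq L^2 \qquad \qquad (1 \leq m \leq m_0, \ 0 \leq j \leq J). $$
\end{lemma}

\begin{proof}
Equip $E$ with the scalar product whose unit ball is the ellipsoid of maximal volume in $E \cap [-1,1]^n$. By John's theorem there is a random vector $z \in E$, supported on the contact points, with $\EE \langle z, v \rangle^2 = \langle v,v \rangle / d$ for all $v \in E$. The coordinate functionals have norm at most one with respect to this scalar product. Therefore $\|z\|_\infty = 1$ and $\EE z(l)^2 \leq 1/d$ for all $l$.

As $1 \leq \|z\|_{p_j} \leq e^{J^2}$, the sequence $(\lfloor \log \|z\|_{p_j} \rfloor)_{j=0}^J$ takes at most $(J^2+1)^J \leq e^{J^2}$ values. We condition $z$ on the most likely value. We then have constants $b_j$ with
$$ b_j \leq \|z\|_{p_j} \leq e b_j \quad \text{for all } j, \qquad \qquad \EE z(l)^2 \leq e^{J^2}/d \quad \text{for all } l. $$
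Put $\eta = 1/(m_0 e^{J^2})$, so that $\PP(|z(l)| > \eta) \leq 1/m_0$. Let $z_1,\ldots,z_{m_0}$ be independent copies of $z$. For a given $l$, the probability that $|z_i(l)| > \eta$ for at least $\lceil L \rceil$ indices $i$ is at most $1/\lceil L \rceil ! < 1/n$. Fix an outcome in which this happens for no $l$.

\medskip Let $m \leq m_0$, and define $y = \max_{i \leq m} |z_i|$ coordinatewise. Then $\sum_{i \leq m} |z_i| \leq L y + m \eta$ in each coordinate. For $p = p_j$ we have $m \eta n^{1/p} \leq 1 \leq \|y\|_p$. Hence, with the usual convention for $p = \infty$,
\begin{equation} \|y\|_p \leq \Big( \sum_{i \leq m} \|z_i\|_p^p \Big)^{1/p} \leq \Big\| \sum_{i \leq m} |z_i| \Big\|_p \leq (L+1) \|y\|_p. \label{eq_disjoint} \end{equation}
The second expression lies between $b_j m^{1/p}$ and $e b_j m^{1/p}$.

Let $x = \sum_{i \leq m} a_i z_i$, where the $a_i$ are independent and uniform in $[-1,1]$. By (\ref{eq_disjoint}), always $\|x\|_p \leq e (L+1) b_j m^{1/p}$. For the opposite inequality put $\beta = 1/(4J+4)$. Conditioning on all coefficients but one, we see that $\PP(|x(l)| < \beta y(l)) \leq \beta$ for each $l$. By Markov's inequality, with probability at least $1 - 2\beta$, the coordinates with $|x(l)| < \beta y(l)$ carry at most half of $\sum_l y(l)^p$. In this case $\|x\|_p \geq \beta \|y\|_p / 2$. For $p = \infty$ the same conclusion follows by considering a coordinate where $y$ is maximal. So with probability at least $1/2$, for all $j$ simultaneously,
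$$ \|x\|_{p_j} \geq \frac{\beta}{2(L+1)} \, b_j m^{1/p_j} \geq L^{-2} \, b_j m^{1/p_j}. $$
We take $x_m$ to be such an $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dist}]
For $0 \leq j \leq J$ and $1 \leq i \leq J$ define
$$ N_j(x) = e^{-j^2/2} \|x\|_{p_j}, \qquad \qquad A_i(x) = \max_{j < i} N_j(x), \qquad \qquad B_i(x) = \max_{j \geq i} N_j(x). $$
The {\it rank} of $i$, denoted by $\nu(i) \in \{0,\ldots,r\}$, is the largest integer $\nu$ such that $\Lambda^\nu$ divides $i$. The two norms are
$$ \|x\| = \max_{0 \leq j \leq J} N_j(x), \qquad \qquad \|x\|' = \max_{1 \leq i \leq J} \left( 1 + \frac{\nu(i)}{r} \right) \frac{A_i(x) + B_i(x)}{2}. $$
They have the required symmetries. Since $\nu(J) = r$, also $\|x\| \leq \|x\|' \leq 2 \|x\|$. Write $s_i = \min \{ A_i, B_i \}$. When $\|x\| = 1$ we have $A_i(x) + B_i(x) = 1 + s_i(x)$, and we claim that moreover
\begin{equation} \max_i s_i(x) \geq e^{-1/2}. \label{eq_neighbor} \end{equation}
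Indeed, H\"older's inequality gives $N_{j-1} N_{j+1} \geq e^{-1} N_j^2$ for $0 < j < J$. At the endpoints, $N_1 \geq e^{-1/2} N_0$ and $N_{J-1} \geq e^{J - 1/2} n^{-\Delta} N_J = e^{-1/2} N_J$. Thus an index $j$ with $N_j(x) = 1$ has a neighbor $j'$ with $N_{j'}(x) \geq e^{-1/2}$, which proves (\ref{eq_neighbor}).

\medskip Set
$$ \tau = 5 \log L, \qquad \qquad m_0 = \lceil \exp(20 \Lambda \tau / \Delta) \rceil, \qquad \qquad \Theta = \Delta \log m_0 \geq 20 \Lambda \tau. $$
We have $3 \log (m_0 e^{J^2}) \leq C L^{2/3 + 1/(3r)} \log L$, so Lemma \ref{lem_profile} applies to any subspace $E$ as in the theorem. Let $b_j$ and $x_m$ be given by that lemma. For $\theta \in \RR$ put
$$ R_i(\theta) = \frac{\max_{j \geq i} b_j e^{-j^2/2 + j \theta}}{\max_{j < i} b_j e^{-j^2/2 + j \theta}}. $$
This function is continuous, and $R_i(\theta + u) \geq e^u R_i(\theta)$ for $u \geq 0$. Hence there is a unique $\theta_i$ with $R_i(\theta_i) = 1$. As $R_i$ is non-increasing in $i$, we have $\theta_1 \leq \ldots \leq \theta_J$. By Lemma \ref{lem_profile}, the ratio $B_i(x_m)/A_i(x_m)$ differs from $R_i(\Delta \log m)$ by a factor of at most $L^4$. Consequently,
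\begin{equation} \begin{aligned}
\Delta \log m \leq \theta_i - \tau \quad & \Longrightarrow \quad A_i(x_m) \geq L \cdot B_i(x_m), \\
\Delta \log m \geq \theta_i + \tau \quad & \Longrightarrow \quad B_i(x_m) \geq L \cdot A_i(x_m).
\end{aligned} \label{eq_sides} \end{equation}

Call $i$ {\it active} if $\tau \leq \theta_i \leq \Theta - \tau$. Let $\nu$ be the maximal rank of an active index, with $\nu = 0$ if there is none. The active indices are consecutive integers, and none of them is a multiple of $\Lambda^{\nu+1}$. So fewer than $\Lambda$ of them have rank $\nu$.

Remove from $[2 \tau, \Theta - 2 \tau]$ the open $\tau$-neighborhoods of the points $\theta_i$, for the active indices $i$ of rank $\nu$. What remains contains an interval of length $\tau \geq \Delta$, and hence it contains a number $\Delta \log m$ with $1 \leq m \leq m_0$. This number is also at distance at least $\tau$ from $\theta_i$ for every inactive $i$. By (\ref{eq_sides}), the vector $y = x_m / \|x_m\|$ satisfies
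$$ s_i(y) \leq 1/L \qquad \qquad \text{for all } i \text{ with } \nu(i) \geq \nu. $$
In view of (\ref{eq_neighbor}), necessarily $\nu \geq 1$. Treating separately the indices of rank less than $\nu$ and the others, we obtain
\begin{equation} \|y\|' \leq \max \left \{ 1 + \frac{\nu - 1}{r}, \ 1 + \frac{1}{L} \right \}. \label{eq_y} \end{equation}

Since $\nu \geq 1$, there is an active index $i$ of rank $\nu$. By (\ref{eq_sides}), the function $A_i - B_i$ is positive at $x_1$ and negative at $x_{m_0}$. The unit sphere of $E$ is connected, so it contains a point $x$ with $A_i(x) = B_i(x) = 1$. Then $\|x\|' \geq 1 + \nu/r$. Comparing with (\ref{eq_y}), we conclude that $\|x\|' - \|y\|' \geq 1/r - 1/L \geq 1/(2r)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_main}]
The bound is trivial for $\eps \geq 1/18$. For smaller $\eps$, apply Theorem \ref{thm_dist} with $r = \lfloor 1/(8 \eps) \rfloor$. The function $f = \| \cdot \|'/2$ is $1$-Lipschitz on the unit sphere of $(\RR^n, \| \cdot \|)$. Its oscillation on the sphere of any subspace as in that theorem is at least $1/(4r) > \eps$. Since $1/(3r) \leq 16 \eps / 3 < 6 \eps$, the bound follows for large $n$.
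\end{proof}

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AlM} Alon, N., Milman, V. D., {\it Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces.} Israel J. Math. 45 (1983).

\bibitem{AmM} Amir, D., Milman, V. D., {\it A quantitative finite-dimensional Krivine theorem.} Israel J. Math. 50 (1985).

\bibitem{B} Bourgain, J., {\it Subspaces of $\ell_N^\infty$, arithmetical diameter and Sidon sets.} Probability in Banach spaces V, Lecture Notes in Math. 1153, Springer, 1985.

\bibitem{FK} Faifman, D., Klartag, B., {\it Lipschitz functions on the infinite-dimensional torus.} Commun. Contemp. Math. 18 (2016), 1550029.

\bibitem{FKM} Faifman, D., Klartag, B., Milman, V. D., {\it On the oscillation rigidity of a Lipschitz function on a high-dimensional flat torus.} arXiv:1402.5589.

\bibitem{FJ} Figiel, T., Johnson, W. B., {\it Large subspaces of $\ell_\infty^n$ and estimates of the Gordon--Lewis constant.} Israel J. Math. 37 (1980).

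\bibitem{GZ} Gin\'e, E., Zinn, J., {\it Some limit theorems for empirical processes.} Ann. Probab. 12 (1984).

\bibitem{G} Gowers, W. T., {\it Lipschitz functions on classical spaces.} European J. Combin. 13 (1992).

\bibitem{J} James, R. C., {\it Uniformly non-square Banach spaces.} Ann. of Math. 80 (1964).

\bibitem{KB} Kaas, R., Buhrman, J. M., {\it Mean, median and mode in binomial distributions.} Statist. Neerlandica 34 (1980).

\bibitem{KM} Klartag, B., Moshe, S., {\it A polynomial bound in Dvoretzky's theorem.} arXiv:2610.03204.

\bibitem{Kr} Krivine, J.-L., {\it Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es.} Ann. of Math. 104 (1976).

\bibitem{Le} Ledoux, M., {\it The concentration of measure phenomenon.} Amer. Math. Soc., 2001.

\bibitem{LT} Ledoux, M., Talagrand, M., {\it Probability in Banach spaces.} Springer, 1991.

\bibitem{Lem} Lemberg, H., {\it Nouvelle d\'emonstration d'un th\'eor\`eme de J.-L. Krivine sur la finie repr\'esentation de $\ell_p$ dans un espace de Banach.} Israel J. Math. 39 (1981).

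\bibitem{Ma} Marton, K., {\it A simple proof of the blowing-up lemma.} IEEE Trans. Inform. Theory 32 (1986).

\bibitem{McD} McDiarmid, C., {\it General percolation and random graphs.} Adv. in Appl. Probab. 13 (1981).

\bibitem{M} Milman, V. D., {\it A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies.} Funct. Anal. Appl. 5 (1971).

\bibitem{MS} Milman, V. D., Schechtman, G., {\it Asymptotic theory of finite dimensional normed spaces.} Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{ORS} Odell, E., Rosenthal, H. P., Schlumprecht, Th., {\it On weakly null FDD's in Banach spaces.} Israel J. Math. 84 (1993).

\bibitem{OS} Odell, E., Schlumprecht, Th., {\it The distortion problem.} Acta Math. 173 (1994).

\bibitem{O} Ojeda-Aristizabal, D., {\it Finite forms of Gowers' theorem on the oscillation stability of $c_0$.} arXiv:1312.4639.

\bibitem{Ta} Talagrand, M., {\it Embedding of $\ell_k^\infty$ and a theorem of Alon and Milman.} Geometric aspects of functional analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995.

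\bibitem{Ty} Tyros, K., {\it Primitive recursive bounds for the finite version of Gowers' $c_0$ theorem.} arXiv:1401.8073.

\end{thebibliography}
}

\end{document}
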